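\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{tikz-cd}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=cyan]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\tX}{{\widetilde{X}}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\title{Kodaira vanishing for surfaces over ramified bases}
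\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when liftability to characteristic zero implies Kodaira vanishing for surfaces in characteristic $p$: the theorem holds for all smooth projective surfaces which lift to a given $p$-adic discrete valuation ring if and only if its absolute ramification index $e$ is less than $p$. For $e<p$, we use Witt vectors to prove a vanishing theorem for $H^1$ in any dimension, which also allows for singularities and for more general base rings. For $e\geq p$, we construct smooth families of surfaces in $\PP^5$ whose special fibre has $H^1(\cO(-1))\neq 0$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The failure of Kodaira's vanishing theorem in characteristic $p$ was discovered by Mumford for normal surfaces and by Raynaud for smooth ones, see \cite{Mumford} and \cite{RaynaudKodaira}. On a surface $X$ with an ample line bundle $L$, the only group at stake is $H^1(X,L^{-1})$, and the work of Deligne and Illusie shows that a nonzero class in this group is an obstruction to lifting $X$ to the Witt vectors. More precisely, they prove the following result, which they attribute to Raynaud, see \cite[Cor.\ 2.8]{DI}:

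\begin{thm}
\label{thm:di}
Let $X$ be a smooth projective variety over a perfect field $k$ of characteristic $p$ which lifts to $W_2(k)$ and let $L$ be an ample line bundle on $X$. Then $H^i(X,L^{-1})=0$ for $i<\min(\dim X,p)$.
\end{thm}

However, a variety which lifts to characteristic zero may do so only over a \emph{ramified} extension of $W(k)$, and then the method of Deligne--Illusie does not apply. Indeed, its other main consequence, the degeneration of the Hodge--de Rham spectral sequence, is false for such surfaces by examples of Lang \cite{Lang}. This leaves the question whether Kodaira vanishing holds for surfaces which lift to characteristic zero, and we are not aware of a previous answer for any ramified base. What is known in mixed characteristic is that the offending classes can be killed by finite covers, by a theorem of Bhatt \cite{Bhatt}, and that relative Kawamata--Viehweg vanishing can fail, by an observation of Totaro reported in the introduction of \cite{BMPSTWW}. For recent vanishing theorems under splitting hypotheses on the special fibre, see \cite{Petrov} and \cite{IY}.

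In this paper, we answer the question for every base. Let $\cO_K$ be a complete discrete valuation ring of mixed characteristic $(0,p)$ with algebraically closed residue field $k$, uniformiser $\pi$ and absolute ramification index $e$.

\begin{thm}
\label{thm:main}
The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item We have $e<p$.
\item For every smooth projective surface $X$ over $k$ which lifts to $\cO_K$ and every ample line bundle $L$ on $X$, we have $H^1(X,L^{-1})=0$.
\item For every closed subscheme $\cX\subseteq\PP^5_{\cO_K}$ which is smooth of relative dimension $2$ over $\cO_K$, the special fibre $X$ satisfies $H^1(X,\cO_X(-1))=0$.
\end{enumerate}
\end{thm}

Both directions follow from stronger statements. For the first one, we write $\fm^{[p]}$ for the ideal generated by the $p$-th powers of the elements of an ideal $\fm$.

\begin{thm}
\label{thm:vanishing}
Let $(R,\fm)$ be a noetherian local ring with perfect residue field of characteristic $p$ and assume that $p\notin\fm^{[p]}$. Let $X$ be a projective scheme over $R/\fm$ which lifts to $R$ and let $L$ be a line bundle on $X$. Then
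\begin{equation*}
H^1(X,L^{-1})=0
\end{equation*}
in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $X$ is weakly normal and has depth at least $2$ at all closed points, and $L$ is ample.
\item $X$ is a smooth surface and $L$ is nef and big.
\end{enumerate}
\end{thm}

\begin{rem}
Case (i) covers normal varieties and simple normal crossings varieties of any dimension $\geq 2$. The line bundle $L$ is not required to lift. For $e<p$, we may take $R=\cO_K/\pi^{e+1}$, which is the smallest quotient of $\cO_K$ in which $p\neq 0$; for $e=1$ and smooth $X$, this recovers the case $i=1$ of Theorem \ref{thm:di}. Another admissible base is $R=W(k)[\![x,y]\!]/(xy-p)$.
\end{rem}

In the opposite direction, we show:

\begin{thm}
\label{thm:examples}
Assume that $e\geq p$ and let $n\geq 2$ and $a\geq 1$ be integers. Then there is a closed subscheme $\cX\subseteq\PP^{2n+1}_{\cO_K}$, smooth of relative dimension $n$ over $\cO_K$, whose special fibre $X$ is connected and satisfies
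\begin{equation*}
\dim_k H^1(X,\cO_X(-m))\geq a\qquad\text{for all }1\leq m\leq a\;.
\end{equation*}
\end{thm}

Note that the line bundles in these examples are very ample. Raynaud asked whether Kodaira vanishing can fail for very ample line bundles, and examples of this in higher dimension were found by Lauritzen and Lauritzen--Rao, see \cite{LR}. We do not know of an earlier such example on a surface, liftable or not.

In terms of the total space, our results have the following consequence for adjoint linear systems on arithmetic threefolds:

\begin{cor}
\label{cor:adjoint}
Let $\cX$ be a flat projective $\cO_K$-scheme whose special fibre $X$ is a normal or simple normal crossings surface and let $\cL$ be an ample line bundle on $\cX$. If $e<p$, then $H^i(\cX,\omega_{\cX/\cO_K}\otimes\cL)=0$ for $i>0$ and the restriction map
\begin{equation*}
H^0(\cX,\omega_{\cX/\cO_K}\otimes\cL)\rightarrow H^0(X,\omega_X\otimes\cL|_X)
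\end{equation*}
is surjective. If $e\geq p$, both conclusions fail for some smooth $\cX$ and very ample $\cL$.
\end{cor}

Let us explain how the same threshold enters the two proofs. If $\tX$ lifts $X$ to $\cO_K/\pi^{e+1}$ and $e<p$, then the Witt vector Frobenius of $\tX$ factors through a ring map $W_{\ell+1}\cO_X\rightarrow W_\ell\cO_\tX$. We use this map to show that a class in $H^1(X,L^{-1})$ lifts to Witt vectors of any length, provided that $L$ is the last of its $p$-power tensor powers to violate vanishing. Such a class gives rise to differential forms with arbitrarily negative twists and hence is zero. Here, the passage from Witt vectors to differential forms is due to Serre \cite{Serre}, and its twisted version in length one is the criterion of Tango and Mukai, see \cite[Thm.\ 1]{Mukai}. Witt vectors twisted by line bundles were applied to vanishing theorems by Tanaka \cite{Tanaka}. The factorisation of the Frobenius is an elementary instance of the identification of its kernel with the divided power hull of the origin, which is basic to the stacky approach to prismatic cohomology of Drinfeld and Bhatt--Lurie, see \cite{Drinfeld} and \cite{APC}.

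If instead $e\geq p$, then $p$ is divisible by $\pi^p$, and this makes a certain Néron blow-up of a constant group scheme over $\PP^N_{\cO_K}$ finite and flat. Its special fibre surjects onto the Frobenius kernel of $\cO(-1)$, i.e.\ onto the varying subgroup of $\alpha_p^{N+1}$ familiar from the pencils of Moret-Bailly \cite{MB}. A relative Godeaux--Serre construction then produces the examples. We point out that the bound $e<p$ also governs purity for abelian schemes and $p$-divisible groups in the work of Vasiu--Zink \cite{VZ}, and that Raynaud's study of the flatness of the Picard scheme in \cite{RaynaudPic} may be viewed as an untwisted precursor of our results. We will not need the main theorems of either paper.

\subsection*{Notation and conventions}

Throughout, $p$ is a fixed prime; the case $p=2$ is allowed. A \emph{lift} of a scheme $X$ over the residue field of a local ring $R$ is a flat $R$-scheme with special fibre $X$. For a reduced noetherian $\mathbb{F}_p$-scheme $X$, we write $\mathcal{K}_X$ for the sheaf of total rings of fractions, and $X$ is called \emph{weakly normal} if every local section of $\mathcal{K}_X$ whose $p$-th power lies in $\cO_X$ already lies in $\cO_X$. This is clear if $X$ is normal. It also holds if $X$ is locally Frobenius split, as one sees by applying a splitting, and hence if $X$ has simple normal crossings.

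For a vector bundle $\mathcal{E}$, we denote by $\VV(\mathcal{E})$ the vector group whose sheaf of sections is $\mathcal{E}$. Torsors are taken in the fppf topology, and a subscript $k$ indicates the special fibre of an $\cO_K$-scheme.

\section{Recollections on Witt vectors}
\label{sect:witt}

We collect the facts about Witt vectors which are used in Section \ref{sect:vanishing}. In this section, $X$ is a scheme of finite type over a perfect field of characteristic $p$.

\subsection{Twists by line bundles}

For any ring $A$, we write elements of $W_\ell(A)$ as $a=(a_0,\dots,a_{\ell-1})$, and $w_j(a)=\sum_{i\leq j}p^ia_i^{p^{j-i}}$ denotes the $j$-th ghost component. The Frobenius $F\colon W_{\ell+1}(A)\rightarrow W_\ell(A)$ is a ring homomorphism of the form
\begin{equation}
\label{eq:frobenius}
F(a)_i=a_i^p+p\,g_i(a_0,\dots,a_{i+1})\;,
\end{equation}
where the $g_i$ are integral polynomials without constant term. The Verschiebung $V$ satisfies $FV=p$ and $a\cdot V(b)=V(F(a)b)$. In particular, $V^jW_\ell(A)/V^{j+1}W_\ell(A)\cong A$ for $j<\ell$, with $a\in W_\ell(A)$ acting through $w_j(a)$.

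We denote by $\varphi$ both the absolute Frobenius of $X$ and the induced endomorphism of $W_\ell\cO_X$, which raises all components to the $p$-th power. For an $\cO_X$-module $\cF$, we regard $\varphi^j_*\cF$ as the $W_\ell\cO_X$-module on which $a$ acts by $a_0^{p^j}$. Thus, we have exact sequences of $W_{\ell+1}\cO_X$-modules
\begin{equation}
\label{eq:restriction}
0\rightarrow\varphi^\ell_*\cO_X\xrightarrow{V^\ell}W_{\ell+1}\cO_X\rightarrow W_\ell\cO_X\rightarrow 0\;.
\end{equation}

\begin{defi}
Let $M$ be a line bundle on $X$. We write $W_\ell M$ for the invertible $W_\ell\cO_X$-module whose transition functions are the Teichmüller lifts of those of $M$. For a $W_\ell\cO_X$-module $\cF$, we put $\cF\langle M\rangle=\cF\otimes_{W_\ell\cO_X}W_\ell M$.
\end{defi}

The functor $\cF\mapsto\cF\langle M\rangle$ is exact and compatible with changing $\ell$. Comparing transition functions, we see that
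\begin{equation}
\label{eq:twist}
(\varphi^j_*\cF)\langle M\rangle\cong\cF\otimes_{\cO_X}M^{p^j}
\end{equation}
as abelian sheaves for any $\cO_X$-module $\cF$. By dévissage, this yields:

\begin{lem}
\label{lem:devissage}
Let $\cF$ be a $W_\ell\cO_X$-module with a finite filtration whose graded pieces are of the form $\varphi^j_*\cO_X$ with $j\geq 1$. If $H^i(X,M^{p^j})=0$ for all $j\geq 1$, then $H^i(X,\cF\langle M\rangle)=0$.\qed
\end{lem}

\subsection{Serre's differential}

For reduced $X$, let $\overline{\Omega}_X$ be the image of $\Omega^1_X$ in $\Omega^1_X\otimes\mathcal{K}_X$. This is a coherent sheaf whose associated points are among the generic points of $X$. The following lemma goes back to \cite{Serre}; we include the argument since we need it for singular $X$.

\begin{lem}
\label{lem:serre}
If $X$ is weakly normal, there is an exact sequence of $W_\ell\cO_X$-modules
\begin{equation*}
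0\rightarrow W_\ell\cO_X\xrightarrow{\varphi}\varphi_*W_\ell\cO_X\xrightarrow{\partial_\ell}\varphi^\ell_*\overline{\Omega}_X\;,\qquad\partial_\ell(a)=\sum_{i=0}^{\ell-1}a_i^{p^{\ell-1-i}-1}\,da_i\;.
\end{equation*}
\end{lem}
\begin{proof}
The first map is injective as $X$ is reduced. Over polynomial rings over $\mathbb{Z}$, we have $dw_{\ell-1}=p^{\ell-1}\partial_\ell$. Since $w_{\ell-1}$ is a ring homomorphism, it follows that, over any ring, $\partial_\ell$ is additive and satisfies
\begin{equation*}
\partial_\ell(ab)=w_{\ell-1}(a)\,\partial_\ell(b)+w_{\ell-1}(b)\,\partial_\ell(a)\;.
\end{equation*}
In characteristic $p$, we have $\partial_\ell\circ\varphi=0$ and therefore $\partial_\ell(\varphi(a)b)=a_0^{p^\ell}\partial_\ell(b)$, which is the asserted linearity.

For exactness in the middle, let $\kappa$ be the function field of a component of $X$ and let $a\in W_\ell(\kappa)$ satisfy $\partial_\ell(a)=0$. We claim that all $a_i$ are $p$-th powers. For $\ell=1$, this holds because $\kappa^p$ is the kernel of $d$. For $\ell>1$, the Cartier operator takes $\partial_\ell(a)$ to $\partial_{\ell-1}(a_0,\dots,a_{\ell-2})$, so $a_0,\dots,a_{\ell-2}\in\kappa^p$ by induction. Then $0=\partial_\ell(a)=da_{\ell-1}$ and the claim follows. Hence, the components of a local section of $\ker\partial_\ell$ are $p$-th powers in $\mathcal{K}_X$, and by weak normality they are $p$-th powers in $\cO_X$.
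\end{proof}

\section{Vanishing for small ramification}
\label{sect:vanishing}

The goal of this section is Theorem \ref{thm:vanishing}. We fix a ring $(R,\fm)$ as in the statement and a scheme $X$ of finite type over $R/\fm$ together with a lift $\tX$ to $R$.

\subsection{Factoring the Frobenius}

Observe that $p\notin\fm^{[p]}+p\fm$: indeed, an equation $p=x+py$ with $x\in\fm^{[p]}$ and $y\in\fm$ would give $p=x/(1-y)\in\fm^{[p]}$. After replacing $R$ by its quotient by this ideal, we may and do assume that $R$ is artinian and that
\begin{equation}
\label{eq:assumption}
p\neq 0\;,\qquad p\fm=0\;,\qquad\fm^{[p]}=0\;.
\end{equation}
Then $X$ and $\tX$ have the same underlying space. As $pR\cong R/\fm$ and $\tX$ is flat, multiplication by $p$ induces an isomorphism $\cO_X\cong p\cO_\tX$.

\begin{lem}
\label{lem:factor}
For any $\ell\geq 1$, the map $F\colon W_{\ell+1}\cO_\tX\rightarrow W_\ell\cO_\tX$ factors through a ring homomorphism
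\begin{equation*}
\Phi\colon W_{\ell+1}\cO_X\rightarrow W_\ell\cO_\tX\;.
\end{equation*}
Moreover, $\Phi$ maps $V^\ell\cO_X$ isomorphically onto $V^{\ell-1}(p\cO_\tX)$.
\end{lem}
\begin{proof}
By (\ref{eq:assumption}), any local section $b$ of $\fm\cO_\tX$ satisfies $pb=0$ and, by the multinomial theorem, also $b^p=0$. Thus, (\ref{eq:frobenius}) shows that $F$ kills every Witt vector whose components lie in $\fm\cO_\tX$. These vectors form the kernel of the surjection $W_{\ell+1}\cO_\tX\rightarrow W_{\ell+1}\cO_X$, so we obtain $\Phi$. If $b$ is a local section of $\cO_X$ with lift $\tilde{b}$, then
\begin{equation*}
\Phi(V^\ell b)=FV^\ell\tilde{b}=pV^{\ell-1}\tilde{b}=V^{\ell-1}(p\tilde{b})\;,
\end{equation*}
since $V^{\ell-1}\colon\cO_\tX=W_1\cO_\tX\rightarrow W_\ell\cO_\tX$ is additive. The last assertion now follows from $\cO_X\cong p\cO_\tX$.
\end{proof}

This allows us to control the obstruction to lifting cohomology classes to longer Witt vectors:

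\begin{prop}
\label{prop:surjective}
Let $M$ be a line bundle on $X$ and $i\geq 0$ an integer such that $H^i(X,M^{p^j})=0$ for all $j\geq 1$. Then the map
\begin{equation*}
H^i(X,W_{\ell+1}M)\rightarrow H^i(X,W_\ell M)
\end{equation*}
is surjective for all $\ell\geq 1$.
\end{prop}
\begin{proof}
Regard $W_\ell\cO_\tX$ as a $W_{\ell+1}\cO_X$-module via $\Phi$ and put $\mathcal{C}=W_\ell\cO_\tX/V^{\ell-1}(p\cO_\tX)$. By Lemma \ref{lem:factor}, the sequence (\ref{eq:restriction}) fits into a commutative diagram of $W_{\ell+1}\cO_X$-modules with exact rows
\begin{equation*}
\begin{tikzcd}
0\ar[r] & \varphi^\ell_*\cO_X\ar[r]\ar[d, equals] & W_{\ell+1}\cO_X\ar[r]\ar[d, "\Phi"] & W_\ell\cO_X\ar[r]\ar[d] & 0 \\
0\ar[r] & \varphi^\ell_*\cO_X\ar[r] & W_\ell\cO_\tX\ar[r] & \mathcal{C}\ar[r] & 0\;.
\end{tikzcd}
\end{equation*}
After twisting by $M$, we see that the boundary map $H^i(X,W_\ell M)\rightarrow H^{i+1}(X,M^{p^\ell})$ of the top row factors through $H^i(X,\mathcal{C}\langle M\rangle)$. It is thus enough to show that the latter group vanishes.

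The $j$-th graded piece of the $V$-filtration on $\mathcal{C}$ is $\cO_\tX$ for $0\leq j<\ell-1$ and $\cO_\tX/p$ for $j=\ell-1$. A local section $a$ of $W_{\ell+1}\cO_X$ acts on it through $w_j(\Phi(a))$, which is congruent to $a_0^{p^{j+1}}$ modulo $\fm$. We refine this filtration using the powers of $\fm$. Since $\cO_\tX$ and $\cO_\tX/p$ are flat over $R$ and $R/p$, respectively, the resulting graded pieces are finite direct sums of copies of $\varphi^{j+1}_*\cO_X$. Hence, Lemma \ref{lem:devissage} applies.
\end{proof}

\subsection{The vanishing theorem}

We now play this off against Lemma \ref{lem:serre}.

\begin{prop}
\label{prop:criterion}
Assume that $X$ is weakly normal and let $M$ be a line bundle on $X$ such that
\begin{equation*}
H^1(X,M^{p^j})=0\quad\text{and}\quad H^0(X,\overline{\Omega}_X\otimes M^{p^j})=0\qquad\text{for }j\gg 0\;.
\end{equation*}
Then $H^1(X,M)=0$.
\end{prop}
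\begin{proof}
The hypotheses also hold for all $M^{p^j}$. By descending induction, we may therefore assume that $H^1(X,M^{p^j})=0$ for all $j\geq 1$. Then Proposition \ref{prop:surjective} shows that $H^1(X,W_\ell M)\rightarrow H^1(X,M)$ is surjective for every $\ell$, and it suffices to prove that the source vanishes for $\ell\gg 0$.

Let $\mathcal{B}_\ell$ be the image of $\partial_\ell$. By Lemma \ref{lem:serre}, there is an exact sequence
\begin{equation*}
H^0(X,\mathcal{B}_\ell\langle M\rangle)\rightarrow H^1(X,W_\ell M)\rightarrow H^1(X,(\varphi_*W_\ell\cO_X)\langle M\rangle)\;.
\end{equation*}
The $V$-filtration on $\varphi_*W_\ell\cO_X$ has graded pieces $\varphi^j_*\cO_X$ for $1\leq j\leq\ell$, so the right-hand term vanishes by Lemma \ref{lem:devissage}. By (\ref{eq:twist}), the left-hand term embeds into $H^0(X,\overline{\Omega}_X\otimes M^{p^\ell})$, which is zero for $\ell\gg 0$.
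\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
We check the hypotheses of Proposition \ref{prop:criterion} for $M=L^{-1}$. For (i), recall the lemma of Enriques--Severi--Zariski--Serre, see \cite[Exp.\ XII, \S 1]{SGA2}: if a coherent sheaf $\cF$ on a projective scheme over a field has depth at least $d$ at all closed points and $L$ is ample, then $H^i(X,\cF\otimes L^{-m})=0$ for $i<d$ and $m\gg 0$. This applies to $\cO_X$ with $d=2$. It also applies to $\overline{\Omega}_X$ with $d=1$, since no generic point of $X$ is closed.

For (ii), the vanishing of $H^1(X,L^{-m})$ for $m\gg 0$ is a theorem of Szpiro \cite{Szpiro}, see also the proof of \cite[Cor.\ 2.8]{DI}. Moreover, $\Omega^1_X$ embeds into a finite sum of copies of some ample line bundle $H$. For $m\gg 0$, the line bundle $H\otimes L^{-m}$ has negative intersection number with the nef line bundle $L$ and thus has no nonzero sections.
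\end{proof}

\section{Finite flat group schemes over projective space}
\label{sect:groups}

We now turn to the construction of the examples, for which we put $B=\PP^N_{\cO_K}$. We first construct a suitable finite locally free group scheme over $B$; this is the only step which uses $e\geq p$. We then find a smooth closed subscheme of $B$ carrying a sufficiently nontrivial torsor under it.

\subsection{A Néron blow-up}

Let $\mathcal{N}\subseteq\cO_{B_k}^{\oplus r}$ be a line subbundle, i.e.\ an invertible subsheaf which is locally a direct summand. We put
\begin{equation*}
\alpha_{\mathcal{N}}=\VV(\mathcal{N})\cap\alpha_{p,B_k}^r\subseteq\mathbb{G}_{a,B_k}^r\;.
\end{equation*}
Locally, and after permuting the coordinates, $\mathcal{N}$ is generated by a section $(1,f_2,\dots,f_r)$. Then $\alpha_{\mathcal{N}}$ is cut out of $\alpha_p^r$ by the equations $x_j=f_jx_1$ for $2\leq j\leq r$. In particular, it is finite locally free of order $p$ over $B_k$.

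\begin{prop}
\label{prop:group}
Assume that $e\geq p$. Then there is a finite locally free commutative group scheme $G$ over $B$ together with a faithfully flat homomorphism $\chi\colon G_k\rightarrow\alpha_{\mathcal{N}}$ over $B_k$.
\end{prop}
\begin{proof}
Choose an elliptic curve $E$ over $W(k)$ with supersingular reduction. Then $E_k[p]$ is an extension of $\alpha_p$ by $\alpha_p$, so there is a faithfully flat homomorphism $\bar{z}\colon E_k[p]\rightarrow\alpha_p$ of degree $p$. We view $\bar{z}$ as a function on $E_k[p]$ and lift it to a function $z$ on $E[p]$. As $\bar{z}^p=0$ and $E$ is defined over $W(k)$, we have
\begin{equation}
\label{eq:divisible}
z^p\in p\,\cO(E[p])\;.
\end{equation}
Let $\Lambda=E[p]^r\times_{W(k)}B=\Spec_B\cA$, a finite locally free group scheme of order $p^{2r}$ over $B$. Let $H\subseteq\Lambda_k$ be the preimage of $\alpha_{\mathcal{N}}$ under $\bar{z}^{\times r}\colon\Lambda_k\rightarrow\alpha_{p,B_k}^r$. Then $H\rightarrow\alpha_{\mathcal{N}}$ is faithfully flat and $H$ is finite locally free of order $p^{r+1}$ over $B_k$. Denote by $\mathcal{I}\subseteq\cA$ the ideal of $H$ in $\Lambda$, which contains $\pi$, and put
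\begin{equation*}
G=\Spec_B\cA'\;,\qquad\cA'=\cA[\mathcal{I}/\pi]\subseteq\cA[1/\pi]\;.
\end{equation*}
This is the Néron blow-up of $\Lambda$ along $H$, see \cite{MRR}; we verify the properties we need directly.

We first show that $G$ is finite over $B$. Over the generic fibre, we have $G=\Lambda$. Near a point of $B_k$, choose a generator $(1,f_2,\dots,f_r)$ of $\mathcal{N}$ as above, lift the $f_j$ to functions on $B$ and let $z_j$ be the pullback of $z$ along the $j$-th projection. Then
\begin{equation*}
\mathcal{I}=(\pi,y_2,\dots,y_r)\;,\qquad y_j=z_j-f_jz_1\;,
\end{equation*}
so that $\cA'$ is generated over $\cA$ by the elements $t_j=y_j/\pi$. By (\ref{eq:divisible}), we have $y_j^p\in p\cA$, and $p\cA\subseteq\pi^p\cA$ because $e\geq p$. Hence $t_j^p\in\cA$. It follows that $\cA'$ is generated as an $\cA$-module by the $p^{r-1}$ monomials $t_2^{i_2}\cdots t_r^{i_r}$ with $0\leq i_j<p$.

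Next, we prove flatness. Let $S$ be the local ring of $B$ at a point of $B_k$ and let $A$, $A'$ and $I$ be the corresponding stalks. Since $IA'=\pi A'$, the monomials above define a surjection
\begin{equation}
\label{eq:surjection}
(A/I)^{\oplus p^{r-1}}\rightarrow A'/\pi A'\;.
\end{equation}
Its source is free over $S/\pi$ of rank $p^{r+1}\cdot p^{r-1}=p^{2r}$. By Nakayama's lemma, there is thus a surjection $S^{\oplus p^{2r}}\rightarrow A'$. As $A'[1/\pi]=A[1/\pi]$ is free of rank $p^{2r}$ over $S[1/\pi]$, this surjection becomes an isomorphism after inverting $\pi$. It is therefore injective, and $A'$ is free of rank $p^{2r}$. Comparing ranks, we now see that (\ref{eq:surjection}) is an isomorphism as well. In other words, the map $G_k\rightarrow\Lambda_k$ factors through a faithfully flat map $G_k\rightarrow H$.

Finally, for any $B$-scheme $T$ which is flat over $\cO_K$, the definition of $\cA'$ gives
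\begin{equation*}
G(T)=\{g\in\Lambda(T): g|_{T_k}\in H(T_k)\}\;,
\end{equation*}
which is a subgroup of $\Lambda(T)$. Since all fibre powers of $G$ over $B$ are flat over $\cO_K$, the Yoneda lemma equips $G$ with the structure of a commutative group scheme for which $G\rightarrow\Lambda$ is a homomorphism. We take $\chi$ to be the composition $G_k\rightarrow H\rightarrow\alpha_{\mathcal{N}}$.
\end{proof}

\subsection{A relative Godeaux--Serre construction}

The next result is a variant of the construction from \cite{Serre}. For finite flat group schemes over a discrete valuation ring, it is carried out in \cite{RaynaudPic} and \cite[\S 2]{BMS}, and the idea of slicing a quotient over a projective base appears in \cite{KV}. The additional point for us is that the slice can be made to embed into the base.

\begin{prop}
\label{prop:gs}
Let $n\geq 1$ and $N\geq 2n+1$ and let $G$ be a finite locally free group scheme over $B=\PP^N_{\cO_K}$. Then there are a closed subscheme $\cX\subseteq B$, smooth of relative dimension $n$ over $\cO_K$, and a $G$-torsor $\mathcal{Y}\rightarrow\cX$ such that $H^0(\mathcal{Y}_k,\cO)=k$.
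\end{prop}
\begin{proof}
Let $\nu$ be the order of $G$ and let $\mathcal{E}=\cO(G)$ be the regular representation, a vector bundle of rank $\nu$ on $B$. Put $s=\nu+n$ and let
\begin{equation*}
P=\Proj_B\mathcal{S}\;,\qquad\mathcal{S}=\Sym\big((\mathcal{E}^{\oplus s})^\vee\big)
\end{equation*}
be the bundle of lines in $\mathcal{E}^{\oplus s}$. A $T$-point of $P$ is a line subbundle $\mathcal{M}\subseteq\mathcal{E}_T^{\oplus s}$, and we let $U\subseteq P$ be the $G$-stable open subscheme where the associated map $\mathcal{M}^{\oplus s}\rightarrow\mathcal{E}_T$ is surjective. The action of $G$ on $U$ is free. Indeed, if $g\in G(T)$ fixes such a point, then it acts on $\mathcal{M}$, and hence on $\mathcal{E}_T$, by a scalar. This scalar is $1$ since $g$ fixes the constant function $1$, so translation by $g$ is the identity and $g=1$. The complement $Z=P\setminus U$ is fibrewise given by the $\nu\times s$ matrices of rank less than $\nu$. Thus, $Z_k$ has codimension at least $s-\nu+1=n+1$ in $P_k$.

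We now form the quotient $q\colon P\rightarrow Q=\Proj_B\mathcal{S}^G$. By the theory of quotients by finite locally free groupoids, see \cite[Exp.\ V, Thm.\ 4.1]{SGA3}, the algebra $\mathcal{S}^G$ is of finite type over $\cO_B$, the map $q$ is finite and surjective and its fibres are the orbits. Moreover, $Q^\circ=Q\setminus q(Z)$ is open with preimage $U$, and $U\rightarrow Q^\circ$ is a $G$-torsor. In particular, $Q$ is projective over $\cO_K$. As $U$ is smooth over $B$ and finite locally free over $Q^\circ$, the map $Q^\circ\rightarrow B$ is smooth by \cite[Prop.\ 17.7.7]{EGA}.

Put $d=\dim P_k=\dim Q_k$ and $c=d-n$, and choose an embedding $Q\subseteq\PP^{N'}_{\cO_K}$. The line bundle $q^*\cO_Q(1)$ is ample and $P_k$ is smooth. After composing with a Veronese embedding, we may thus assume by Serre duality and Serre vanishing that
\begin{equation}
\label{eq:serrevanishing}
H^i(P_k,q^*\cO_Q(-j))=0\qquad\text{for all }i<d\text{ and }j\geq 1\;.
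\end{equation}
Let $h_1,\dots,h_c$ be general linear forms on $\PP^{N'}_k$ and let $X\subseteq Q_k$ be their zero scheme. Since $\dim q(Z_k)<c$, we have $X\subseteq Q^\circ_k$. By Bertini's theorem, the intersection is transverse, so that $X$ is smooth of pure dimension $n$.

We claim that $X\rightarrow B_k$ is a closed immersion. The fibres of $Q^\circ_k\rightarrow B_k$ are smooth of dimension $d-N$. Hence, the pairs of distinct points in a common fibre form a family of dimension at most $2d-N$, and the tangent directions to the fibres form a family of dimension at most $2d-N-1$. Each such pair or direction spans a line in $\PP^{N'}_k$, and the vanishing of $h_1,\dots,h_c$ on this line imposes $2c$ independent linear conditions. As
\begin{equation*}
2c=2d-2n>2d-N\;,
\end{equation*}
a general $X$ contains none of these pairs and directions. So the proper map $X\rightarrow B_k$ is injective on points and on tangent vectors, which proves the claim.

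The preimage $Y=q^{-1}(X)$ is the zero scheme of $c$ sections of $q^*\cO_Q(1)$ on $P_k$ and has codimension $c$. Thus, $\cO_Y$ is resolved by the Koszul complex of these sections. Since $c<d$, it follows from (\ref{eq:serrevanishing}) that $H^0(Y,\cO_Y)=H^0(P_k,\cO)=k$.

Finally, lift the $h_i$ to linear forms over $\cO_K$ and let $\cX\subseteq Q$ be their zero scheme. As $\cX$ is proper over $\cO_K$, every nonempty closed subset of $\cX$ meets $X$. Therefore, $\cX$ is contained in $Q^\circ$. It is smooth of relative dimension $n$ along $X$ by the Jacobian criterion, and hence everywhere. In the same way, $\cX\rightarrow B$ is finite, and then it is a closed immersion by Nakayama's lemma. We take $\mathcal{Y}=q^{-1}(\cX)$.
\end{proof}

\section{Proof of the main result}
\label{sect:proof}

It remains to combine the two constructions of Section \ref{sect:groups} and to deduce the statements from the introduction.

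\begin{proof}[Proof of Theorem \ref{thm:examples}]
Let $B=\PP^{2n+1}_{\cO_K}$. For $1\leq m\leq a$, the monomials of degree $m$ realise $\cO_{B_k}(-m)$ as a line subbundle of a trivial bundle $\cO_{B_k}^{\oplus r_m}$. Proposition \ref{prop:group} provides a finite locally free group scheme $G^{(m)}$ over $B$ together with a homomorphism
\begin{equation*}
\chi^{(m)}\colon G^{(m)}_k\rightarrow\VV(\cO_{B_k}(-m))
\end{equation*}
which is nonzero on every fibre over $B_k$. We apply Proposition \ref{prop:gs} to $G=\prod_{m=1}^a(G^{(m)})^a$ and denote the special fibre of the resulting torsor $\mathcal{Y}\rightarrow\cX$ by $Y\rightarrow X$. Note that $X$ is connected because $Y$ is.

Fix $m$ and let $\mathrm{pr}_1,\dots,\mathrm{pr}_a\colon G\rightarrow G^{(m)}$ be the projections. For $\lambda\in k^a$, put $\chi_\lambda=\sum_i\lambda_i\,\chi^{(m)}\circ\mathrm{pr}_i$. Pushing out $Y$ along $\chi_\lambda$ gives a torsor under $\VV(\cO_X(-m))$, and taking its class defines a $k$-linear map
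\begin{equation*}
k^a\rightarrow H^1(X,\cO_X(-m))\;.
\end{equation*}
We show that this map is injective. If $\lambda$ lies in the kernel, the pushout is trivial. This means that there is a section $\sigma\in H^0(Y,\cO_X(-m)|_Y)$ such that
\begin{equation*}
\sigma(gy)=\sigma(y)+\chi_\lambda(g)
\end{equation*}
for all scheme-valued points $(g,y)$ of $G_k\times_{B_k}Y$. However, $\cO_X(-m)|_Y$ is a subbundle of $\cO_Y^{\oplus r_m}$ and $H^0(Y,\cO_Y)=k$, so $\sigma$ is a tuple of constants. Hence $\sigma(gy)=\sigma(y)$. Fixing a point $y\in Y(k)$, we conclude that $\chi_\lambda$ vanishes on the fibre of $G_k$ over the image of $y$ in $B_k$. This forces $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $R=\cO_K$, we have $\fm^{[p]}=(\pi^p)$, so the condition $p\notin\fm^{[p]}$ is equivalent to $e<p$. Thus, (i) implies (ii) by Theorem \ref{thm:vanishing}. Clearly, (ii) implies (iii), and (iii) implies (i) by the case $n=2$ of Theorem \ref{thm:examples}.
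\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:adjoint}]
The surface $X$ is Cohen--Macaulay. Hence, $\cF=\omega_{\cX/\cO_K}\otimes\cL$ is flat over $\cO_K$ and restricts to $\omega_X\otimes L$, where $L=\cL|_X$. By Serre duality, $H^i(X,\cF|_X)$ is dual to $H^{2-i}(X,L^{-1})$. For $i\geq 2$, this group vanishes, so $H^i(\cX,\cF)=0$ by Nakayama's lemma. The long exact sequence for multiplication by $\pi$ on $\cF$ then shows that
\begin{equation*}
H^1(\cX,\cF)/\pi\cong H^1(X,L^{-1})^\vee
\end{equation*}
and that the cokernel of the restriction map on $H^0$ is the $\pi$-torsion of $H^1(\cX,\cF)$.

If $e<p$, then $H^1(\cX,\cF)=0$ by Theorem \ref{thm:vanishing} and both conclusions follow. If $e\geq p$, take $\cX$ as in Theorem \ref{thm:examples} with $n=2$ and $\cL=\cO_\cX(1)$. Then $H^1(\cX,\cF)$ is nonzero, and it is a torsion module by Kodaira vanishing on the generic fibre. Thus, both conclusions fail.
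\end{proof}

Finally, we note that for $e\geq p$, no part of the range of Kodaira's theorem survives except for degree zero:

\begin{cor}
Assume that $e\geq p$ and let $0<i<n$. Then there are a smooth projective $\cO_K$-scheme $\cX$ of relative dimension $n$ and a very ample line bundle $\cL$ on $\cX$ such that $H^i(\cX_k,\cL^{-1}|_{\cX_k})\neq 0$.
\end{cor}
\begin{proof}
Let $\cX'$ be an example of relative dimension $n-i+1\geq 2$ from Theorem \ref{thm:examples}. Take $\cX=\cX'\times\PP^{i-1}$ and $\cL=\cO(1)\boxtimes\cO(i)$. As $H^{i-1}(\PP^{i-1}_k,\cO(-i))\neq 0$, the claim follows from the Künneth formula.
\end{proof}

\begin{rem}
Our arguments do not decide whether $H^i(X,L^{-1})$ vanishes for $2\leq i<\dim X$ when $1<e<p$. Proposition \ref{prop:surjective} holds in all degrees, but the proof of Proposition \ref{prop:criterion} is specific to $H^1$. We also do not know whether the condition $p\notin\fm^{[p]}$ in Theorem \ref{thm:vanishing} is necessary for every base ring $R$; Theorem \ref{thm:examples} shows that it is for $R=\cO_K$.
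\end{rem}

\end{document}
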